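# The Szegő approximation of the half-wave equation on the line up to the optimal time scale

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pocovnicu proved that solutions of the cubic half-wave equation on $\mathbb R$ with positive-frequency data of size $\varepsilon$ follow the cubic Szegő equation for times at most of order $\varepsilon^{-2}\log(1/\varepsilon)$, assuming a bound on the Szegő solution. We prove that, below the energy norm, the approximation holds for every datum up to time $\varepsilon^{-3+\delta}$, and that the exponent $3$ is optimal. In the $H^s$ norm of the original theorem we reach time $\varepsilon^{-2-\beta}$ with the optimal error, assuming only polynomial growth of the Szegő solution.

## 1. Results

Let $D=-i\partial_x$, let $\Pi$ be the projection onto nonnegative frequencies, and put $\Pi_-=1-\Pi$ and $H^s_+=\Pi H^s(\mathbb R)$. Throughout, $s>1/2$ and $W_0\in H^s_+$. Let $v$ and $W$ solve
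$$i\partial_tv-|D|v=|v|^2v,\qquad v(0)=\varepsilon W_0,\tag{HW}$$
$$i\partial_\tau W=\Pi(|W|^2W),\qquad W(0)=W_0.$$
Both problems are globally well posed in $H^s$. The first conserves mass and energy, and the second conserves the $L^2$ and $\dot H^{1/2}$ norms; see [P11a, CP]. We study the error
$$\mathcal R_\varepsilon(t,x)=v(t,x)-\varepsilon W(\varepsilon^2t,x-t).$$

### Previous results

Pocovnicu [P13] proved the following for $0\le\alpha\le\frac12$ and small $\delta>0$. If $\|W(\tau)\|_{H^s}\le C(\log\varepsilon^{-\delta})^\alpha$ for all $\tau$, then
$$\|\mathcal R_\varepsilon(t)\|_{H^s}\lesssim\varepsilon^{2-C_0\delta}\qquad\text{for }0\le t\le\varepsilon^{-2}(\log\varepsilon^{-\delta})^{1-2\alpha}.\tag{1.1}$$
On the circle, Gérard and Grellier [GG12] had reached times of order $\varepsilon^{-2}\log(1/\varepsilon)$.

To my knowledge this logarithmic time scale has not been improved for general data. It is the one used by Choffrut and Pocovnicu [CP]. It is also the one used by Chen [C], who deduces logarithmic growth of Sobolev norms for generic smooth solutions of (HW). Gérard, Lenzmann, Pocovnicu and Raphaël [GLPR] go beyond it for a special two-soliton family of the focusing equation.

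### New results

For $u\in H^s_+$, let $H_uf=\Pi(u\bar f)$ be the Hankel operator on $L^2_+$. Its square $K_u=H_u^2$ is nonnegative and trace class. Put $K_0=K_{W_0}$. We say that $W_0$ has *simple spectrum* if the nonzero eigenvalues of $K_0$ are simple.

**Theorem A (all data).** For every $W_0\in H^s_+$, $\delta>0$ and $0\le\theta<\frac12$,
$$\sup_{0\le t\le\varepsilon^{-3+\delta}}\|\mathcal R_\varepsilon(t)\|_{H^\theta}=o(\varepsilon)\qquad(\varepsilon\to0).$$
If $W_0$ has simple spectrum, this also holds for $\theta=\frac12$.

**Theorem B (error bounds).** The following hold for $\varepsilon\le\varepsilon_0$. The constants $C,\varepsilon_0$ depend only on $s$, on $\|W_0\|_{H^{1/2}}$ and, in (i), on $\delta>0$.

(i) For all $t\ge0$, $\ \|\mathcal R_\varepsilon(t)\|_{L^2}\le C\varepsilon^{2-\delta}(1+\varepsilon^2t)^{3/2}$.

(ii) There is $k=k(s)$ with the following property. Let $T_*\ge1$ and $\Lambda=1+\sup_{0\le\tau\le T_*}\|W(\tau)\|_{H^s}$. If $\varepsilon(T_*\Lambda)^k\le1$, then
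$$\|\mathcal R_\varepsilon(t)\|_{H^s}\le C\varepsilon^2T_*^{1/2}\qquad\text{for }0\le t\le T_*\varepsilon^{-2}.$$

Part (ii) contains (1.1) and replaces the loss $\varepsilon^{-C_0\delta}$ by at most $|\log\varepsilon|^{1/2}$. If $\|W(\tau)\|_{H^s}$ grows at most polynomially, it applies with $T_*=\varepsilon^{-\beta}$ for some $\beta>0$. I do not claim that this $\beta$ is optimal. The error in (ii) and the exponent $3$ in Theorem A are optimal, by the next result.

**Theorem C (sharpness).** Let $W_0\neq0$ be rational, so that $K_0$ has finite rank, and assume it has simple spectrum. An example is $W_0=1/(x+i)$. There are $c,\tau_0,A_0>0$ such that, for each $A\ge A_0$ and all sufficiently small $\varepsilon$:

(i) $\|\mathcal R_\varepsilon(t)\|_{L^2}\ge c\,\varepsilon^2(\varepsilon^2t)^{1/2}$ for $\tau_0\varepsilon^{-2}\le t\le A\varepsilon^{-3}$;

(ii) $\|\mathcal R_\varepsilon(A\varepsilon^{-3})\|_{L^2}\ge c\,\varepsilon$.

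Inserting Theorem B into Chen's gluing argument improves his logarithmic rate to a power.

**Corollary D.** For each $s>\frac12$ there is $\kappa>0$ such that, for a dense $G_\delta$ set of data in $\bigcap_mH^m(\mathbb R)$, the solution of the equation in (HW) satisfies $\limsup_{t\to\infty}t^{-\kappa}\|v(t)\|_{H^s}=\infty$.

### Method

The logarithmic barrier in (1.1) comes from Gronwall's lemma. We instead run the proof of the Gérard–Pushnitski explicit formula [GP] along the half-wave flow, for which the Szegő Lax pair [GG10, P11a] holds approximately. All errors then grow polynomially. The breakdown at time $\varepsilon^{-3}$ is caused by radiation: the Szegő solitons lose mass to negative frequencies and slow down.

## 2. The negative frequencies

We write $\|\cdot\|_q$ for the $L^q$ norm, and $\|\cdot\|$ for the $L^2$ norm or the operator norm. Set
$$h=\varepsilon^2,\quad\tau=ht,\quad T=1+\tau,\quad v(t,x)=\varepsilon U(\tau,x-t),$$
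$$u=\Pi U,\quad w=\Pi_-U,\quad d=u-W,\quad N=|U|^2U.$$
Thus $\varepsilon^{-1}\mathcal R_\varepsilon$ is a translate of $d+w$. A prime denotes $\partial_\tau$. With
$$G[g](\tau,x)=\int_0^\tau g(\sigma,x-2\sigma/h)\,d\sigma,$$
equation (HW) becomes
$$iu'=\Pi N,\qquad w(\tau,x-2\tau/h)=-i\,\Pi_-G[N](\tau,x).\tag{2.1}$$
Conservation of mass and energy gives
$$\|U\|=\|W_0\|,\qquad\|U\|_{\dot H^{1/2}}^2\le\|W_0\|_{\dot H^{1/2}}^2+\tfrac h2\|W_0\|_4^4.\tag{2.2}$$
Hence $U,u,w,u'$ are uniformly bounded in $L^q$ for each $2\le q<\infty$.

**Proposition 1.** Let $A\ge1$ and $0<\delta<\frac14$. There is $\alpha\in(0,1)$, depending only on $s$ and $\delta$, such that for small $h$ and $0\le\tau\le Ah^{-1/2}$,
$$\|w\|_{C^\alpha}\le\eta:=h^{1-\delta},\qquad\|w\|\le C\sqrt{h\tau}.$$
Here the $C^\alpha$ norm includes the sup norm. The constant $C$ and the threshold for $h$ depend only on $A,\delta,s,\|W_0\|_{H^{1/2}}$.

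*Proof.* Choose $q$ so large that $3/q<\delta$ and $\alpha:=1/(2q)<s-\frac12$. Then $w$ is continuous in time with values in $C^\alpha$, and $w(0)=0$. By a continuity argument we may assume $\|w\|_{C^\alpha}\le h^{3/4}$ on $[0,\tau]$.

For a continuous function $g\in C^1([0,\tau];L^1)$,
$$\frac2hG[g](\tau,x)=\Big[\int_{x-2\sigma/h}^\infty g(\sigma)\Big]_{\sigma=0}^{\sigma=\tau}-\int_0^\tau\Big(\int_{x-2\sigma/h}^\infty g'(\sigma)\Big)d\sigma.\tag{2.3}$$
Applying this to $|g|^\ell$, with $1\le\ell<\infty$, gives
$$\|G[|g|^\ell]\|_\infty\lesssim hT\sup_{[0,\tau]}\big(\|g\|_\ell+\|g'\|_\ell\big)^\ell.\tag{2.4}$$

*Step 1: a flux bound without the factor $T$.* Let $n=|u|^2u$. Since $\bar un$ is real and $\|N-n\|\lesssim\|w\|_\infty$,
$$(|u|^2)'=-2\operatorname{Im}(\bar u\,\Pi_-n)+O_{L^1}(h^{3/4}).$$
For $f\in L^2_+$ and $g\in L^1\cap L^2$, the Fourier transform of $\bar f\,\Pi_-g$ vanishes on $[0,\infty)$. At $-\xi<0$ it is bounded by $\|g\|_1\int_0^\xi|\hat f|$. Hardy's inequality therefore gives
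$$\Big\|\int_x^\infty\bar f\,\Pi_-g\Big\|_{L^2_x}\lesssim\|f\|\,\|g\|_1.$$
So $j(\sigma,x)=\int_x^\infty\bar u\,\Pi_-n$ satisfies $\|j\|+\|j'\|\lesssim1$. By Cauchy–Schwarz and (2.4), $G[|j|]\lesssim Th^{1/2}\lesssim1$. Now (2.3) gives $G[|u|^2]\lesssim h$. Also $G[|w|^2]\le Th^{3/2}\lesssim h$. Using (2.4) for the fourth power of $u$, we obtain
$$G[|U|^2]\lesssim h,\qquad G[|U|^4]\lesssim hT.\tag{2.5}$$

*Step 2: the $L^2$ bound.* By Cauchy–Schwarz,
$$\|G[N]\|^2\le\|G[|U|^2]\|_\infty\int_0^\tau\|U\|_4^4\,d\sigma\lesssim h\tau.$$
By (2.1), this is the claimed bound for $\|w\|$.

*Step 3: the Hölder bound.* Hölder's inequality, (2.4) and (2.5) give
$$G[|U|^2|g|]\le G[|U|^2]^{1-2/q}\,G[|U|^4]^{1/q}\,G[|g|^q]^{1/q}\lesssim h^{1-1/q}\sup_{[0,\tau]}\big(\|g\|_q+\|g'\|_q\big).$$
The same holds with $U$ replaced by a spatial translate.

Let $\delta_lf=f(\cdot+l)-f$, with $|l|\le1$. Sobolev embedding gives $\|\delta_lf\|_\ell\lesssim|l|^{1/\ell}\|f\|_{H^{1/2}}$ for $2\le\ell<\infty$. Taking $\ell=q$ and $\ell=2q$, we get $\|\delta_lu\|_q+\|\delta_lu'\|_q\lesssim|l|^\alpha$. Moreover
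$$|N|\le|U|^2(|u|+|w|),\qquad|\delta_lN|\lesssim\big(|U|^2+|U(\cdot+l)|^2\big)\big(|\delta_lu|+|\delta_lw|\big).$$
Apply the preceding estimate with $g=u$ and $g=\delta_lu$. For the terms in $w$, use (2.5) and the bootstrap assumption. This yields $\|G[N]\|_{C^\alpha}\lesssim h^{1-1/q}$. Interpolation with Step 2 gives $\|G[N]\|_q\lesssim h^{1-3/q}$.

Finally, $\|\Pi_-g\|_{C^\alpha}\lesssim\|g\|_{C^\alpha}+\|g\|_q$. This follows from the Littlewood–Paley characterization of $C^\alpha$ at high frequencies, and from the Riesz and Bernstein inequalities at low frequencies. Thus $\|w\|_{C^\alpha}\le Ch^{1-3/q}\le\eta<h^{3/4}$, which closes the bootstrap. ∎

From now on $0\le\tau\le Ah^{-1/2}$, and $h$ is so small that Proposition 1 applies and $\eta T\le1$. We take $A=1$ except in Section 6. The constants in Sections 3 and 6 are independent of $A$.

## 3. An approximate explicit formula

### Operator identities

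Write $\langle f,g\rangle=\int f\bar g$, $\hat f(\xi)=\int e^{-ix\xi}f$ and $f\otimes g=\langle\cdot,g\rangle f$. On $L^2_+$ let $\mathcal T_bf=\Pi(bf)$ and, for $\xi\ge0$, $S_\xi f=\Pi(e^{-i\xi x}f)$. The operator $H_u$ is antilinear, and
$$\langle H_uf,g\rangle=\langle H_ug,f\rangle,\qquad2\pi\|H_u\|_{HS}^2=\|u\|_{\dot H^{1/2}}^2,\qquad K_u=\mathcal T_{|u|^2}-\mathcal T_u\mathcal T_{\bar u}.$$
Since $\langle u,f\rangle=\widehat{H_uf}(0+)$, we have $u\perp\ker K_u$.

Let $\mathcal D=\{f\in L^2_+:\hat f\in H^1(0,\infty)\}$, with its natural norm. For $f\in\mathcal D$ define
$$\widehat{Xf}=i\partial_\xi\hat f\ \text{ on }(0,\infty),\qquad If=\hat f(0+),\qquad|f|_*=\|f\|+|If|.$$
Identities (3.1)–(3.4) below are standard; see [GP, GG26]. We have $S_\xi=e^{-i\xi X}$. So for $z=x+iy$ with $y>0$, $(X-z)^{-1}=i\int_0^\infty e^{i\xi z}S_\xi\,d\xi$. The holomorphic extension of $f\in L^2_+$ therefore satisfies
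$$2\pi i\,f(z)=I(X-z)^{-1}f,\qquad|f(z)|\le y^{-1/2}\|f\|.\tag{3.1}$$
For $f,g\in\mathcal D$, integration by parts gives
$$\langle Xf,g\rangle-\langle f,Xg\rangle=-\tfrac i{2\pi}\,If\,\overline{Ig}.\tag{3.2}$$
For $b\in L^2\cap L^\infty$, differentiating the convolution $\hat b*\hat f$ shows that $\mathcal T_b$ is bounded on $\mathcal D$, with
$$[X,\mathcal T_b]f=\tfrac i{2\pi}(If)\,\Pi b,\qquad I\mathcal T_bf=\textstyle\int bf.\tag{3.3}$$
Consequently
$$[X,K_u]f=\tfrac i{2\pi}\big((If)H_uu-\langle f,u\rangle u\big),\qquad IK_uf=\langle f,H_uu\rangle.\tag{3.4}$$

**Lemma 2.** If $u\in H^s_+$ and $\psi\in H^3(\mathbb R)$, then $\psi(K_u)$ is bounded on $\mathcal D$, and
$$|\psi(K_u)f|_*+\|[X,\psi(K_u)]f\|\le C(\|u\|_{H^{1/2}})\,\|\psi\|_{H^3}\,|f|_*.$$

*Proof.* The operator $K_u$ is bounded on $\mathcal D$, hence so is $e^{itK_u}$. The second identity in (3.4) gives $|e^{itK_u}f|_*\lesssim\langle t\rangle|f|_*$. The first, with Duhamel's formula, then gives $\|[X,e^{itK_u}]f\|\lesssim\langle t\rangle^2|f|_*$. Integrate against $\hat\psi(t)$. ∎

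Lemma 2 has three consequences.

- The resolvent of $K_u$ at any point outside its spectrum is bounded on $\mathcal D$.
- Let $P$ be the projection onto the eigenspace of a nonzero eigenvalue of $K_u$. Then $P\mathcal D\subset\mathcal D$. Since $\mathcal D$ is dense and $P$ has finite rank, $\operatorname{Ran}P\subset\mathcal D$.
- If this eigenvalue is simple, then $Pu\ne0$ (see also [GG26, §3]). Otherwise (3.4) gives $Ie=0$ and $Xe\in\mathbb Ce$ for the eigenvector $e$, and this ODE for $\hat e$ forces $e=0$.

### The conjugated flow

Let $B=\mathcal T_U\mathcal T_{\bar U}$, and solve $V'=-iBV$ with $V(0)=1$. Then $V$ is unitary, and $V,V^*$ preserve $\mathcal D$. Put
$$\mathbf H=V^*H_uV,\quad\mathbf K=\mathbf H^2,\quad\mathbf X=V^*XV,\quad p=V^*u,\quad m=\mathbf Hp,\quad L=\frac1{2\pi}\int_0^\tau p\otimes p\,d\sigma.$$

**Lemma 3.** We have
$$\mathbf K'=O(\eta),\qquad p'=-i\mathbf Kp+O(\eta),\qquad m'=O(\eta),\tag{3.5}$$
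and, for fixed $f\in\mathcal D$,
$$(IVf)'=O(\eta\|f\|),\qquad\mathbf X'f=\tfrac1{2\pi}\langle f,p\rangle p+O(\eta|f|_*).\tag{3.6}$$

*Proof.* Let $Mf=U\bar f$ on $L^2$. On $L^2_+$ we have $H_u=\Pi M\Pi$, $B=\Pi M\Pi_-M\Pi$ and $H_u'=-i\Pi M^3\Pi$. Inserting $1=\Pi+\Pi_-$ twice gives
$$\Pi M^3\Pi=H_u^3+BH_u+H_uB+\mathcal E,\qquad\mathcal E=\Pi M\Pi_-M\Pi_-M\Pi.$$
If $g=\Pi_-g$, then $\Pi_-Mg=[\Pi_-,w]\bar g$. By Proposition 1, the kernel of this commutator is bounded by $C\eta|x-x'|^{\alpha-1}$. Define $1/q_\pm=(1\pm\alpha)/2$. By the Hardy–Littlewood–Sobolev inequality, the commutator maps $L^{q_+}$ to $L^{q_-}$ with norm $O(\eta)$. Also, $M$ maps $L^2\to L^{q_+}$ and $L^{q_-}\to L^2$ with norm at most $\|U\|_{2/\alpha}$. Hence $\|\mathcal E\|\lesssim\eta$.

By antilinearity of $H_u$,
$$\mathbf H'=V^*(iBH_u+iH_uB+H_u')V=-i\mathbf H^3+O(\eta).$$
Next, $\Pi N=(B+K_u)u+\Pi(|U|^2w)$, which gives the equation for $p$. In $(\mathbf H^2)'$ and $(\mathbf Hp)'$ the main terms cancel, again by antilinearity. This proves (3.5).

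Let $r=\Pi(U\bar w)$, so that $\|r\|\lesssim\eta$. By (3.3),
$$IBf=\langle f,r\rangle,\qquad[X,B]f=\tfrac i{2\pi}\big(\langle f,u\rangle u+(If)r\big).$$
The first identity gives the bound for $(IVf)'$, and hence $|IVf|\lesssim|f|_*$. Inserting the second in $\mathbf X'=-iV^*[X,B]V$ completes (3.6). ∎

The same computation applies to $W$ in place of $U$, with no error terms. We mark the resulting objects with a superscript $0$. Thus
$$\mathbf K^0=K_0,\qquad p^0=e^{-i\tau K_0}W_0,\qquad IV^0=I,\qquad\mathbf X^0=X+L^0.$$
Put $\Delta=L-L^0$. Integrating (3.5) gives, successively,
$$\|\mathbf K-K_0\|\lesssim\eta T,\qquad\|p-p^0\|\lesssim\eta T^2,\qquad\|\Delta\|\lesssim\eta T^3.\tag{3.7}$$

### Recovering the solution

Fix $0<y\le1$, and put $f_z=(X-z)^{-1}W$ for $z=x+iy$. By Plancherel's theorem and (3.1),
$$\int_{\mathbb R}|f_z|_*^2\,dx\lesssim\int_0^\infty\|S_\xi W\|^2d\xi+\|W\|^2\lesssim\|W\|_{H^{1/2}}^2\lesssim1.\tag{3.8}$$
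For a smooth function $\phi$ on $[0,\infty)$, define
$$\mathcal N_y(\phi)=\sup_{\tau}\ \sup_{Z\text{ unitary}}\Big\|\big[Z(X-z)(1-\phi(K_W))f_z\big](z)\Big\|_{L^2_x}.$$

**Lemma 4.** We have
$$\|e^{-yD}d\|\lesssim\eta T^2+y^{-1/2}\big(C_\phi\,\eta T+\|\Delta\phi(K_0)\|\big)+\mathcal N_y(\phi).$$
In particular, taking $\phi=1$,
$$\|e^{-yD}d\|\lesssim y^{-1/2}\eta T^3.\tag{3.9}$$

*Proof.* Let $Z=V(V^0)^*$. Then $\|u-ZW\|=\|p-p^0\|\lesssim\eta T^2$. For $g\in\mathcal D$, integrating (3.6) gives $|IZg-Ig|\lesssim\eta T\|g\|$ and
$$V^*[X,Z]g=(\mathbf X-\mathbf X^0)(V^0)^*g=\Delta(V^0)^*g+O(\eta T|g|_*).$$
By (3.1),
$$\big[(Z-1)(X-z)g\big](z)=\frac{IZg-Ig}{2\pi i}-\big([X,Z]g\big)(z),$$
and the right side is bounded by $Cy^{-1/2}\big(\eta T|g|_*+\|\Delta(V^0)^*g\|\big)$.

Take $g=\phi(K_W)f_z$. Then $|g|_*\le C_\phi|f_z|_*$ by Lemma 2, and $(V^0)^*g=\phi(K_0)(V^0)^*f_z$. Now write
$$d=(u-ZW)+(Z-1)(X-z)g+(Z-1)(X-z)(1-\phi(K_W))f_z.$$
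Evaluate at $z$, take the $L^2_x$ norm, and use (3.8). ∎

## 4. Proof of Theorem B

**(i)** We may assume $\delta<\frac14$. The claim is $\|d+w\|\lesssim(\eta T^3)^{1/2}$. If $\eta T^3\ge1$, it follows from conservation of mass. Otherwise $\tau\le h^{-1/2}$. Since $d$ is bounded in $H^{1/2}$,
$$\|d\|\le\|e^{-yD}d\|+Cy^{1/2}.\tag{4.1}$$
Apply (3.9) with $y=\eta T^3$, and use Proposition 1 for $w$.

**(ii)** Take $\delta=\frac15$, so that $\eta\le h^{3/4}$. We will choose $k\ge4$, so $T_*\le h^{-1/8}$. Let $\mathsf P$ denote any quantity $C(T_*\Lambda)^{k'}$ with $k'$ depending only on $s$. We work on an interval $[0,\tau_1]\subset[0,T_*]$ on which
$$\|d\|_{H^s}+\|w\|_{H^s}\le h^{3/8}.$$
Write $\|g\|_{\mathcal Y}=\|g\|_\infty+\|g\|_{\dot H^s}$. The fractional Leibniz rule gives $\|fg\|_{H^s}\lesssim\|f\|_{H^s}\|g\|_{\mathcal Y}$.

*Negative frequencies.* Since $\Pi_-(u^2\bar w)=0$,
$$\Pi_-N=\Pi_-(|u|^2u+2|u|^2w)+O_{H^s}(\mathsf Ph^{3/4}).$$
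Let $g$ be $|u|^2u$ or $|u|^2$. Both $g$ and $g'$ are bounded by $\mathsf P$ in $L^1\cap H^s$. Integration by parts in time gives
$$|\widehat{G[g]}(\tau,\xi)|\le\frac h{2|\xi|}\Big(|\hat g(0,\xi)|+|\hat g(\tau,\xi)|+\int_0^\tau|\widehat{g'}(\sigma,\xi)|\,d\sigma\Big).$$
Since $|\xi|^{s-1}\in L^2(-1,1)$, this and (2.3) yield $\|G[g]\|_{\mathcal Y}\le\mathsf Ph$.

The function $\tilde w(\sigma,x)=w(\sigma,x-2\sigma/h)$ satisfies $\|\tilde w\|_{H^s}+\|\tilde w'\|_{H^s}\le\mathsf P$, by (2.1). Therefore
$$G[|u|^2w]=G[|u|^2]\,\tilde w-\int_0^\tau G[|u|^2]\,\tilde w'\,d\sigma=O_{H^s}(\mathsf Ph).$$
With (2.1) and Proposition 1, we conclude that $\|w\|_{\mathcal Y}\le\mathsf Ph^{3/4}$.

*Positive frequencies.* It follows that
$$id'=\Pi(2|W|^2d+W^2\bar d)+O_{H^s}(\mathsf Ph^{3/4}).$$
Fix $0<\gamma<\min(1,s-\frac12)$. We claim that
$$\|[\langle D\rangle^s,|W|^2]d\|+\|\Pi(W^2\bar d)\|_{H^s}\lesssim\Lambda^2\|d\|_{H^{s-\gamma}}.$$
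For the first term, use Young's inequality and
$$|\langle\xi\rangle^s-\langle\zeta\rangle^s|\lesssim\langle\xi-\zeta\rangle^s+\langle\xi-\zeta\rangle^\gamma\langle\zeta\rangle^{s-\gamma}.$$
In the second term the frequency of $W^2$ is at least the output frequency, so it is bounded by $C\|W^2\|_{H^s}\|\hat d\|_1$. This proves the claim.

Since $|W|^2$ is real, the $H^s$ energy estimate gives
$$\|d(\tau)\|_{H^s}\le C\Lambda^2\int_0^\tau\|d\|_{H^{s-\gamma}}\,d\sigma+\mathsf Ph^{3/4}.$$
Splitting frequencies at $1/y$ and using (3.9),
$$\|d\|_{H^{s-\gamma}}\lesssim y^\gamma\|d\|_{H^s}+y^{-s-1/2}\eta T_*^3.$$
Choose $y^\gamma=(\Lambda^2T_*)^{-1}$. The Gronwall factor is then bounded, and $\|d\|_{H^s}\le\mathsf Ph^{3/4}$.

For $k$ large, the hypothesis gives $\mathsf Ph^{1/4}\le C$. Together with $\|w\|\lesssim\sqrt{h\tau}$, we get
$$\|d\|_{H^s}+\|w\|_{H^s}\le C\sqrt{hT_*}\le Ch^{7/16}.$$
This closes the bootstrap for small $h$ and proves (ii). ∎

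## 5. Proof of Theorem A

The bound $\|\Delta\|\lesssim\eta T^3$ is useful only for $t\ll\varepsilon^{-8/3}$. To go further, we first show that the small eigenvalues of $K_W$ can be discarded, uniformly in time. We then gain a factor $T$, up to a logarithm, on each remaining eigenspace.

**Lemma 5.** For each $y\in(0,1]$ and $\gamma>0$ there is a smooth $\phi$, vanishing near $0$, with $\mathcal N_y(\phi)\le\gamma$.

*Proof.* Write $H=H_W$ and $K=K_W$. For $\kappa>0$ put
$$R=(K+\kappa)^{-1},\qquad b=RW,\qquad a=RHW.$$
Then $Hb=a$ and $Ha=W-\kappa b$. For $\xi>0$,
$$\int e^{i\xi x}(|a|^2+\kappa|b|^2)=\langle e^{i\xi x}a,Hb\rangle+\langle e^{i\xi x}b,W-Ha\rangle=\langle e^{i\xi x}b,W\rangle=\overline{\hat a(\xi)},$$
because the two terms containing $H$ both equal $\int e^{i\xi x}ab\overline W$. Hence $|a|^2+\kappa|b|^2=a+\bar a$, that is,
$$|1-a|^2+\kappa|b|^2=1\quad\text{on }\mathbb R.$$
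(This is the analogue of the unitarity relation for Jost solutions in Zakharov–Shabat scattering.) By the Poisson formula, $|1-a(z)|\le1$ and $\sqrt\kappa\,|b(z)|\le1$ in the upper half-plane.

Since $\langle S_\xi W,g\rangle=\widehat{Hg}(\xi)$, we have $\langle f_z,g\rangle=2\pi i\,(Hg)(z)$ for $g\in L^2_+$. Thus $\langle Rf_z,W\rangle=2\pi i\,a(z)$. By (3.4),
$$\kappa IRf_z=If_z-\langle f_z,a\rangle=2\pi i\kappa\,b(z).$$
So (3.4) gives $[X,R]f_z=-R[X,K]Rf_z=b(z)a-a(z)b$, and
$$(X-z)\kappa Rf_z=(1-a(z))\cdot\kappa b+\sqrt\kappa\,b(z)\cdot\sqrt\kappa\,a.$$
The two scalar coefficients are bounded by $1$. The two vectors do not depend on $z$, and
$$\|\kappa b\|^2+\|\sqrt\kappa\,a\|^2=\kappa\langle RW,W\rangle=\kappa\langle(K_0+\kappa)^{-1}W_0,W_0\rangle=:\mu(\kappa).$$
Since $W_0\perp\ker K_0$, we have $\mu(\kappa)\to0$ as $\kappa\to0$. For every unitary $Z$ and every $\tau$ we obtain
$$\big\|[Z(X-z)\kappa Rf_z](z)\big\|_{L^2_x}\le2\mu(\kappa)^{1/2}.\tag{5.1}$$

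Let $\phi_\kappa(\lambda)=\prod_{n=1}^3\frac\lambda{\lambda+n\kappa}$. By partial fractions, $1-\phi_\kappa=\sum_{n=1}^3c_n\frac{n\kappa}{\lambda+n\kappa}$ with numerical constants $c_n$. Take $\chi\in C_c^\infty(-1,1)$ equal to $1$ near $0$. For $0<\nu<\kappa/2$ put
$$\psi=\phi_\kappa\,\chi(\cdot/\nu),\qquad\phi=\phi_\kappa-\psi.$$
Then $\phi$ vanishes near $0$. Since $\phi_\kappa$ vanishes to third order at $0$, $\|\psi\|_{H^3}\le C_\kappa\nu^{1/2}$. Also
$$(X-z)\psi(K)f_z=\psi(K)W+[X,\psi(K)]f_z.$$
We estimate this by Lemma 2, (3.1) and (3.8), and the partial fractions by (5.1). The result is
$$\mathcal N_y(\phi)\le C\mu(3\kappa)^{1/2}+C_\kappa\,y^{-1/2}\nu^{1/2}.$$
Choose $\kappa$ small, then $\nu$ small. ∎

**Lemma 6.** Let $\lambda>0$ be an eigenvalue of $K_0$, of any multiplicity, with eigenprojection $P$. There are $c,C>0$, depending on $W_0$ and $\lambda$, such that
$$\|\Delta P\|\le C\eta T^2\log(1+T)\qquad\text{whenever }\eta T^2\log(1+T)\le c.$$

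*Proof.* Let $Q=1-P$ and $\rho=p\otimes p$.

*Step 1: the off-diagonal block.* By (3.5), $\rho'=-i[K_0,\rho]+O(\eta T)$. Hence
$$\rho-\rho(0)=-2\pi i[K_0,L]+O(\eta T^2).$$
The same holds for $\rho^0$ and $L^0$, without error. By (3.7), $[K_0,L]=O(1)$ and $[K_0,\Delta]=O(\eta T^2)$. Since $K_0-\lambda$ is invertible on $\operatorname{Ran}Q$,
$$QLP=O(1),\qquad Q\Delta P=O(\eta T^2).\tag{5.2}$$

*Step 2: evolution in the diagonal block.* Let $P(\tau)$ be the Riesz projection of $\mathbf K$ for a small fixed circle around $\lambda$. Then $P(\tau)'=O(\eta)$. Put
$$E=P(\mathbf K-K_0)P=O(\eta T),\qquad\tilde p=PP(\tau)p=Pp+O(\eta T).$$
We have $(P(\tau)p)'=-i\mathbf KP(\tau)p+O(\eta)$, and $P(\mathbf K-K_0)QP(\tau)=O(\eta^2T^2)=O(\eta)$. Hence $\tilde p'=-i(\lambda+E)\tilde p+O(\eta)$.

Set $\varrho=\frac1{2\pi}\tilde p\otimes\tilde p$ and $\Gamma=\varrho-\varrho(0)$. Since $PL^0P=\tau\varrho(0)$,
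$$\Gamma'=-i[E,\varrho]+O(\eta),\qquad P\Delta P=\int_0^\tau\Gamma\,d\sigma+O(\eta T^2).\tag{5.3}$$

*Step 3: an algebraic constraint.* Let $f,g\in\operatorname{Ran}P$ be unit vectors. We compute
$$\langle[\mathbf X,\mathbf K]f,g\rangle=\langle\mathbf X(\mathbf K-\lambda)f,g\rangle-\langle\mathbf Xf,(\mathbf K-\lambda)g\rangle$$
in two ways. Note that it vanishes at $\tau=0$.

First, by (3.4) it equals $\frac i{2\pi}\big((IVf)\langle m,g\rangle-\langle\rho f,g\rangle\big)$. Subtracting the value at $\tau=0$ and using Lemma 3, we find that it is $-i\langle\Gamma f,g\rangle+O(\eta T)$.

Second, move $\mathbf X$ to the right in the first term, using (3.2). The boundary term is $O(\eta T)$, because
$$IV(\mathbf K-\lambda)f=\langle f,m\rangle-\lambda IVf$$
vanishes at $\tau=0$ and has derivative $O(\eta)$. By (3.6) and (5.2), $\mathbf Xf=PLPf+O(1)$, and likewise for $g$. Also $(\mathbf K-\lambda)P=O(\eta T)$. So the expression equals $\langle[PLP,E]f,g\rangle+O(\eta T)$.

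Comparing the two computations,
$$\Gamma=-i[E,PLP]+O(\eta T).\tag{5.4}$$

*Step 4: conclusion.* Let $Y=\int_0^\tau\Gamma\,d\sigma-T\Gamma$. By (5.3), $PLP=T\varrho+Y+O(1)$. As long as $\|Y\|\le1$, equations (5.3) and (5.4) give $\Gamma=T\Gamma'+O(\eta T)$, that is,
$$(\Gamma/T)'=O(\eta/T).$$
Since $\Gamma(0)=0$, we get $\|\Gamma\|\lesssim\eta T\log T$, and so $\|Y\|\lesssim\eta T^2\log T$. For small $c$, the bound $\|Y\|\le1$ therefore persists. The lemma now follows from (5.2) and (5.3). ∎

**Proof of Theorem A.** We may assume $\delta<\frac14$. The time range is $\tau\le h^{-1/2+\delta/2}$. Use Proposition 1 with $\eta=h^{1-\delta/2}$, so that $\eta T^2\log(1+T)\to0$. All limits below are uniform on this range.

Fix $y$ and $\gamma$, and take $\phi$ from Lemma 5. The operator $\phi(K_0)$ is a finite linear combination of eigenprojections for nonzero eigenvalues. So $\|\Delta\phi(K_0)\|\to0$ by Lemma 6. Lemma 4 and (4.1) give
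$$\limsup_{h\to0}\ \sup_\tau\|d\|\le C(\gamma+y^{1/2}).$$
Hence $\|d\|\to0$. Also $\|w\|\to0$ by Proposition 1. Interpolation with the $H^{1/2}$ bound proves the theorem for $\theta<\frac12$.

Suppose now that the nonzero eigenvalues $\lambda_j$ of $K_0$ are simple, with projections $P_j$. Then
$$\varphi_j=\mathbf 1_{\{\lambda_j\}}(K_W)W/\|P_jW_0\|$$
is a unit eigenvector of $K_W$. By the Weierstrass theorem, $\varphi_j$ is approximated in $L^2$, uniformly in $\tau$, by vectors $F(K_W)W$ with $F$ a polynomial. By the Hölder and Riesz inequalities, each such vector is bounded in $L^4$ uniformly in $\tau$. Since $\|d\|_4\to0$ and $\|H_d\|\lesssim1$, we get $\|H_d\varphi_j\|\to0$ for each $j$.

Thus $\sum_{j\le n}\|H_u\varphi_j\|^2\to\sum_{j\le n}\lambda_j$. By (2.2),
$$\|H_u\|_{HS}^2+\tfrac1{2\pi}\|w\|_{\dot H^{1/2}}^2\le\sum_j\lambda_j+O(h).$$
Splitting the Hilbert–Schmidt norm along the span of $\varphi_1,\dots,\varphi_n$ and its orthogonal complement, we find
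$$\limsup_{h\to0}\ \sup_\tau\big(\|H_d\|_{HS}^2+\|w\|_{\dot H^{1/2}}^2\big)\lesssim\sum_{j>n}\lambda_j.$$
Letting $n\to\infty$ gives the case $\theta=\frac12$. ∎

## 6. Proof of Theorem C

Take $\eta=h^{9/10}$, so that $\eta T^{3/2}\to0$ uniformly for $\tau\le\tau_*:=Ah^{-1/2}$. Let $\lambda_1,\dots,\lambda_n$ be the nonzero eigenvalues of $K_0$, with rank-one projections $P_j$. Let $\lambda_j(\tau)$ and $P_j(\tau)$ be the nearby eigenvalues and projections of $\mathbf K$. Their derivatives are $O(\eta)$. By (3.5), $\|P_j(\tau)p\|=\|P_jW_0\|+O(\eta T)$, and hence also $\|P_jp\|=\|P_jW_0\|+O(\eta T)$.

**Step 1: radiation.** By (2.1) and Plancherel's theorem,
$$\|w(\tau)\|^2=\frac h{4\pi}\int_0^\infty\Big|\int_0^\tau e^{i\omega\sigma}\hat N(\sigma,-h\omega/2)\,d\sigma\Big|^2d\omega.\tag{6.1}$$
We have $\|N-|u|^2u\|_1\lesssim\eta$. For $\xi>0$,
$$\int e^{i\xi x}|u|^2u=\langle u,S_\xi H_uu\rangle=\langle Vp,S_\xi Vm\rangle.$$
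Here $m=m(0)+O(\eta T)$, and $m(0)\in\operatorname{Ran}K_0\subset\mathcal D$. By (3.6),
$$\|(S_\xi-1)Vm(0)\|\le\xi\|\mathbf Xm(0)\|\lesssim\xi T.$$
So for bounded $\omega>0$,
$$\hat N(\sigma,-h\omega/2)=\sum_jJ_j(\sigma)+O(\eta T),\qquad J_j=\langle p,P_jm(0)\rangle.$$
These functions satisfy $J_j'=-i\lambda_jJ_j+O(\eta T)$. Moreover $|J_1|=\sqrt{\lambda_1}\,\|P_1W_0\|^2+O(\eta T)\ge c>0$.

Let $F_j(\omega)=\int_0^\tau e^{i\omega\sigma}J_j\,d\sigma$. Integration by parts gives
$$|\omega-\lambda_j|\,|F_j(\omega)|\lesssim1+\eta T^2\qquad(\omega\in\mathbb R),$$
and Plancherel's theorem gives $\|F_1\|_{L^2(\mathbb R)}\ge c\sqrt\tau$. Restrict (6.1) to a compact interval in $(0,\infty)$ that has $\lambda_1$ in its interior and contains no other $\lambda_j$. We obtain
$$h^{-1/2}\|w(\tau)\|\ge c\sqrt\tau-C(1+\eta T^2).$$
For a large fixed $\tau_0$ and small $h$, it follows that
$$\|w(\tau)\|^2\ge ch\tau\qquad(\tau_0\le\tau\le\tau_*).\tag{6.2}$$
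Since $w\perp d$, this proves (i).

**Step 2: soliton positions.** Choose a unit vector $e_j(0)\in\operatorname{Ran}P_j$, and let $e_j(\tau)$ be the normalization of $P_j(\tau)e_j(0)$. Then $e_j'=O(\eta)$ in $L^2$. The operator $\mathbf K$ is $C^1$ in $\tau$ as an operator on $\mathcal D$. By Lemma 2 so are its resolvents, and therefore $e_j$ is $C^1$ with values in $\mathcal D$. Define
$$x_j=\operatorname{Re}\langle\mathbf Xe_j,e_j\rangle.$$
By (3.4), $IVe_j=\langle e_j,m\rangle/\lambda_j(\tau)$. This is $O(1)$ and has derivative $O(\eta)$. By (3.6), it follows that $IVe_j'=O(\eta)$.

Again by (3.4), $(\lambda_j(\tau)-\mathbf K)\mathbf Xe_j=[\mathbf X,\mathbf K]e_j=O(1)$. So the component of $\mathbf Xe_j$ orthogonal to $e_j$ is bounded. By (3.2), $\operatorname{Im}\langle\mathbf Xe_j,e_j\rangle$ is bounded too. Hence
$$\|(\mathbf X-x_j)e_j\|+|IVe_j|\lesssim1.\tag{6.3}$$
Since $\operatorname{Re}\langle e_j',e_j\rangle=0$,
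$$x_j'=\operatorname{Re}\Big(\langle\mathbf X'e_j,e_j\rangle+\langle(\mathbf X-x_j)e_j',e_j\rangle+\langle(\mathbf X-x_j)e_j,e_j'\rangle\Big).$$
By (3.2) and (6.3), the last two terms are $O(\eta)$. Thus (3.6) gives
$$x_j'=\tfrac1{2\pi}\|P_j(\tau)p\|^2+O(\eta).$$
For the Szegő solution, (6.3) also holds, and $(x_j^0)'=\frac1{2\pi}\|P_jW_0\|^2$ exactly.

Now $\sum_j\|P_jW_0\|^2=\|W_0\|^2$, whereas $\sum_j\|P_j(\tau)p\|^2\le\|u\|^2=\|W_0\|^2-\|w\|^2$. By (6.2),
$$\sum_j(x_j^0-x_j)(\tau_*)\ge\frac1{2\pi}\int_0^{\tau_*}\|w\|^2d\sigma-C\eta\tau_*\ge cA^2$$
for small $h$. So $(x_j^0-x_j)(\tau_*)\ge cA^2/n$ for some $j$.

**Step 3: separation.** At time $\tau_*$, put $e=Ve_j$ and $\varphi=V^0e_j^0$. These are unit eigenvectors of $K_u$ and $K_W$ respectively. By (3.2) and (6.3),
$$(x_j^0-x_j)\langle e,\varphi\rangle=\langle(X-x_j)e,\varphi\rangle-\langle e,(X-x_j^0)\varphi\rangle+\tfrac i{2\pi}Ie\,\overline{I\varphi}=O(1),$$
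with a constant independent of $A$. For $A$ large, this gives $|\langle e,\varphi\rangle|\le\frac12$. Apart from the simple eigenvalue $\lambda_j(\tau_*)$, the spectrum of $K_u$ stays at a fixed distance from $\lambda_j$. Hence
$$c\le\|(K_u-\lambda_j)\varphi\|=\|H_uH_d\varphi+H_dH_W\varphi\|.$$
The vector $H_W\varphi$ is a bounded multiple of $\varphi$. Since $K_0$ has finite rank, $\varphi$ equals $F(K_W)W$ up to a phase, for a fixed polynomial $F$. So $\|\varphi\|_4\lesssim1$, and
$$c\lesssim\|d\|_4\lesssim\|d\|^{1/2}\|d\|_{\dot H^{1/2}}^{1/2}\lesssim\|d\|^{1/2}.$$
This proves (ii). ∎

## 7. Proof of Corollary D

The argument is Chen's [C], with Theorem B in place of (1.1). Let $\Phi_t$ be the half-wave flow. We use two known facts.

- For $W_0=\frac1{x+i}-\frac2{x+2i}$, one has $\|W(\tau)\|_{H^s}\asymp\tau^{2s-1}$ as $\tau\to\infty$ [P11b].
- For $f,g\in H^s$ and fixed $t$, $\ \Phi_t(f+g(\cdot-l))-\Phi_tf-(\Phi_tg)(\cdot-l)\to0$ in $H^s$ as $|l|\to\infty$ [C, Lemma 2.1].

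Apply Theorem B(ii) to this $W_0$, with $T_*=\varepsilon^{-\beta}$ and $\beta>0$ small. At time $t_\varepsilon=\varepsilon^{-2-\beta}$ it gives
$$\|\Phi_{t_\varepsilon}(\varepsilon W_0)\|_{H^s}\ge c\,\varepsilon\,t_\varepsilon^{2\kappa},\qquad2\kappa=\frac{\beta(2s-1)}{2+\beta}.$$
The set $O_n=\{f:\|\Phi_tf\|_{H^s}>nt^\kappa\text{ for some }t>n\}$ is open in $\bigcap_mH^m$. To see that it is dense, fix $f$, $m$ and $a>0$. Add to $f$ a sum of $\lfloor a^2\varepsilon^{-2}\rfloor$ sufficiently separated translates of $\varepsilon W_0$. Distant translates are almost orthogonal, so this changes $f$ by at most $C_ma$ in $H^m$. By the second fact, the $H^s$ norm of the new solution at time $t_\varepsilon$ is at least $ca\,t_\varepsilon^{2\kappa}$. This exceeds $nt_\varepsilon^\kappa$ for small $\varepsilon$. By Baire's theorem, $\bigcap_nO_n$ is the required set. ∎
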